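\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\sph}{\mathbb S}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cU}{\mathcal U}

\title{Area growth and curvature gaps for minimal surfaces in spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two theorems on closed minimal surfaces in spheres of arbitrary codimension. First, for every $N=2^k\geq4$ we construct infinitely many connected, linearly full minimal surfaces in $\sph^N$ which are embedded by first eigenfunctions and have area less than $2\pi N$. Hence the least area grows exactly linearly with the codimension, and the same holds for the least volume in every dimension. Second, we prove Simon's conjecture for every $s\geq1$: if the Gauss curvature of a closed minimal surface in a sphere lies between $2/((s+1)(s+2))$ and $2/(s(s+1))$, then it is constant.
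\end{abstract}
\maketitle

\section{Introduction}

The coordinate functions of a closed minimal surface in the unit sphere $\sph^N$ are Laplace eigenfunctions with eigenvalue $2$. This fact restricts both the area and the curvature of the surface, and it is the origin of two classical gap problems. Both have a model in the work of Calabi \cite{Calabi}. A linearly full minimal $2$-sphere lies in a sphere of even dimension $2s$ and has area at least $2\pi s(s+1)$. The minimal $2$-spheres of constant curvature are the standard immersions by spherical harmonics of degree $s$, and their curvatures are
\[
 K_s\triangleq\frac{2}{s(s+1)},\qquad s=1,2,\dots .
\]

For surfaces of arbitrary topology, area estimates go back to the heat kernel comparison of Cheng--Li--Yau \cite{CLY}. Colding--Minicozzi \cite{CM} bounded the codimension of a self-shrinker linearly by its entropy. Recently Wang--Xie \cite{WX} combined the heat trace with Riesz means to obtain explicit area gaps. In particular, they showed that a closed, linearly full minimal immersion $f:M^2\to\sph^N$ satisfies
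\begin{equation}\label{eq:WX}
 \Area(f)>\frac{9\pi}{20}(N+5),
\end{equation}
and they gave a linear bound for the volume in every dimension.

Calabi's bound is quadratic in $N$, whereas \eqref{eq:WX} is linear. A disjoint union of great spheres has linear area, but we know of no earlier connected example that does. Our first theorem shows that connectedness gives no improvement in the order of growth, even for embeddings by first eigenfunctions.

\begin{theorem}\label{thm:area}
Let $N=2^k$ with $k\geq2$, and let $\ell\geq N/2$ be an integer. The closed connected nonorientable surface $M$ with
\[
 \chi(M)=N\Bigl(1-\frac{\ell(N-1)}4\Bigr)
\]
admits a linearly full minimal embedding $f:M\to\sph^N$ with the following properties.
\begin{enumerate}
\item[{\rm(1)}] $\Area(f)<2\pi N$.
\item[{\rm(2)}] The first eigenvalue of the induced metric is $2$, and its multiplicity is $N+1$.
\end{enumerate}
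\end{theorem}

Write $\omega_n\triangleq\Vol(\sph^n)$. Together with \eqref{eq:WX}, Theorem~\ref{thm:area} has the following consequence.

\begin{corollary}\label{cor:growth}
\begin{enumerate}
\item[{\rm(1)}] For $N\geq3$, let $a(N)$ be the infimum of the areas of closed connected minimal surfaces which are linearly full in a unit sphere of dimension at least $N$. Then
\[
 \frac{9\pi}{20}(N+5)\leq a(N)<4\pi N.
\]
\item[{\rm(2)}] For every $n\geq3$ and $N=2^k\geq4$, there is a closed connected embedded minimal $n$-submanifold, linearly full in $\sph^{N+n-1}$, of volume less than $N\omega_n$.
\end{enumerate}
\end{corollary}

The construction belongs to the reflection method of Lawson \cite{Lawson}. The closest earlier work is that of Karpukhin--Kusner--McGrath--Stern \cite{KKMS1,KKMS2}, who used equivariant eigenvalue optimization to embed surfaces by first eigenfunctions in $\sph^3$ and $\sph^4$ with area below $8\pi$. For $N=4$, the existence statement in Theorem~\ref{thm:area} is contained in \cite{KKMS2}. To reach large codimension, we arrange the reflections according to the powers of a primitive element of the field with $N$ elements. Affine groups of finite fields were used by Biggs \cite{Biggs} to construct symmetric maps, and by Burger--Colbois \cite{BC} to force large eigenvalue multiplicity. We also borrow the enlargement of the target sphere from Karpukhin--Stern \cite{KS}, and our nodal arguments are related to those of Choe--Soret \cite{CS}.

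The second gap problem concerns curvature. In 1980, U.~Simon conjectured that a closed minimal surface in a sphere with $K_{s+1}\leq K\leq K_s$ has constant curvature. The cases $s=1$ and $s=2$ are classical \cite{BKSS,KoS}. For larger $s$, the results known to us need additional hypotheses or a shorter interval; see \cite{BJRW,DGL} and the account in \cite{Lei}. We derive the conjecture from an intrinsic eigenvalue estimate. Eigenvalues are listed as $0=\lambda_0<\lambda_1\leq\cdots$, with multiplicity.

\begin{theorem}\label{thm:spectral}
Let $g$ be a smooth metric on the $2$-sphere with Gauss curvature $K$. If $s\geq1$ and $s^2\leq j\leq s^2+2s$, then
\begin{equation}\label{eq:spectral}
 s(s+1)\min K\leq\lambda_j\leq s(s+1)\max K.
\end{equation}
Both inequalities are strict unless $K$ is constant.
\end{theorem}

\begin{theorem}\label{thm:simon}
Let $f:M^2\to\sph^N$ be a closed connected minimal immersion.
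\begin{enumerate}
\item[{\rm(1)}] If $M$ is a sphere or a projective plane, then there is an integer $s\geq1$ such that either $K\equiv K_s$ or $\min K<K_s<\max K$.
\item[{\rm(2)}] If $K_{s+1}\leq K\leq K_s$ for some integer $s\geq1$, then $K\equiv K_s$ or $K\equiv K_{s+1}$.
\end{enumerate}
\end{theorem}

The proof of Theorem~\ref{thm:spectral} uses the classical raising and lowering operators of a surface, as in Guillemin--Kazhdan \cite{GK}. The idea of comparing eigenvalues along this ladder is not ours. We recall it, and the lower bound in \eqref{eq:spectral} for positive curvature, from a preprint of Lin--Wang--Xu \cite{LWX}, which we cite from memory. Here we run the comparison in both directions and apply it to the eigenvalue $2$. We have not seen this application stated, but it is short, and it may have been observed independently.

We do not settle the least-area problem in higher codimension, which asks whether every closed minimal surface that is not totally geodesic has area at least $6\pi$, and at least $2\pi^2$ if it is orientable. This is known in $\sph^3$ \cite{MN}, for tori \cite{NW}, and for embedded surfaces in $\sph^4$ with nonzero normal Euler number \cite{BK,CLW}. Nor do we determine the best constant in Corollary~\ref{cor:growth}.

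\vspace{2mm}
{\bf Plan of the paper.} Section~\ref{sec:prelim} contains two estimates for branched minimal immersions and a lemma on nodal sets. In Section~\ref{sec:area} we construct the surfaces and prove Theorem~\ref{thm:area} and Corollary~\ref{cor:growth}. Section~\ref{sec:simon}, which is independent of the other two, proves Theorems~\ref{thm:spectral} and~\ref{thm:simon}.

\section{Preliminaries on branched minimal surfaces and nodal sets}\label{sec:prelim}

\subsection{Branched minimal immersions}

Let $M$ be a closed connected surface with a conformal structure, not necessarily orientable. A \emph{branched minimal immersion} is a nonconstant, weakly conformal harmonic map $f:M\to\sph^n$. In a conformal coordinate centered at any point $p$, it has an expansion
\begin{equation}\label{eq:branch}
 f(z)-f(p)=\re(az^\nu)+O(|z|^{\nu+1}),\qquad a\neq0,\quad a\cdot a=0,
\end{equation}
which may be differentiated; see \cite{GOR}. The order $\nu=\nu(p)\geq1$ equals $1$ outside a finite set.

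We write $\Delta$, $\nabla$ and $dA$ for the quantities of the induced metric, so that $\Delta f=-2f$. The expressions $|\nabla\phi|^2dA$ and $\Delta\phi\,dA$ depend only on the conformal structure. Thus the Rayleigh quotient $\int|\nabla\phi|^2dA/\int\phi^2dA$ on $H^1(M)$ defines a discrete spectrum with smooth eigenfunctions, even when $f$ has branch points.

For immersions, the next lemma is contained in \cite{LiYau} and \eqref{eq:WX}. We give a proof that allows branch points.

\begin{lemma}\label{lem:branched}
Let $f:M\to\sph^n$ be a branched minimal immersion.
\begin{enumerate}
\item[{\rm(1)}] $\Area(f)\geq4\pi\nu(p)$ for every $p\in M$.
\item[{\rm(2)}] The coordinate functions of $f$ span a space of dimension at most $17\Area(f)/(4\pi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $t\triangleq\langle f,f(p)\rangle$ and $\Lambda\triangleq\log\frac2{1-t}\geq0$. We have $\Delta t=-2t$ and $|\nabla t|^2\leq1-t^2$. Hence, where $t<1$,
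\[
 \Delta\Lambda=-\frac{2t}{1-t}+\frac{|\nabla t|^2}{(1-t)^2}\leq1.
\]
By \eqref{eq:branch}, the set $\{t=1\}$ is finite, and at each of its points $\Lambda$ has a singularity $-2\nu\log|z|$. Therefore, as measures,
\begin{equation}\label{eq:log}
 \Delta\Lambda\,dA\leq dA-4\pi\nu(p)\delta_p .
\end{equation}
Integration gives (1).

For (2), set $\Theta\triangleq(1-t)\Lambda$, so that $0\leq\Theta\leq2/e$. Its Laplacian has no atoms, and
\[
 \Delta\Theta=2t(\Lambda-1)-\frac{|\nabla t|^2}{1-t}\geq2t(\Lambda-1)-(1+t).
\]
The function $\psi\triangleq\Lambda-2\Theta+2$ is positive, and \eqref{eq:log} gives
\[
 (\Delta\psi+4\psi)\,dA\leq(11+6t-4\Theta)\,dA-4\pi\delta_p\leq17\,dA-4\pi\delta_p.
\]
A linear combination $\phi$ of the coordinates satisfies $\Delta\phi^2+4\phi^2\geq0$. Multiplying by $\psi$ and integrating by parts, we obtain
\[
 4\pi\phi(p)^2\leq17\int_M\phi^2\,dA.
\]
Let $\{\phi_i\}$ be an $L^2$-orthonormal basis of the span, and take $\phi=\sum_i\phi_i(p)\phi_i$. Then $4\pi\sum_i\phi_i(p)^2\leq17$. Integrating in $p$ proves (2).
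\end{proof}

\subsection{Nodal sets in a disk}

We use the following standard facts about a nonzero solution of $\Delta_0\phi+V\phi=0$ on a connected surface, where $\Delta_0$ is the Laplacian of a smooth metric and $V$ is smooth; see \cite{Cheng}. The solution does not vanish on an open set. Near a zero, its nodal set consists of finitely many arcs, which bound sectors of alternating sign. At a \emph{singular zero}, where $d\phi$ also vanishes, there are at least four sectors. On a closed surface the nodal set is a finite graph.

Let $D$ be the open unit disk. We say that a function \emph{alternates} on $J\subset\partial D$ if it has the signs $+,-,+,-$ at four points of $J$ taken in cyclic order.

\begin{lemma}\label{lem:cross}
Let $\phi\in C(\overline D)$ be a nonzero solution in $D$ of an equation as above, with a singular zero $z_0\in D$. Suppose that the closure of every nodal domain contains a point of $J\subset\partial D$ at which $\phi\neq0$. Then $\phi$ alternates on $J$.
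\end{lemma}

\begin{proof}
Choose four consecutive sectors $S_1,\dots,S_4$ at $z_0$. There are simple paths $c_i$ from $z_0$ to points $p_i\in J$ such that $c_i$ starts in $S_i$, meets $\partial D$ only at $p_i$, and has $\phi\neq0$ except at $z_0$. Since the signs differ, $c_2\cup c_4$ meets $c_1\cup c_3$ only at $z_0$.

If $c_1$ and $c_3$ had a second common point, their union would contain a Jordan curve through $z_0$ separating $S_2$ from $S_4$. One of $c_2,c_4$ would then lie inside this curve, which is impossible because both end on $\partial D$. Hence $c_1\cup c_3$ is a crosscut of $D$. It separates $p_2$ from $p_4$, and the lemma follows.
\end{proof}

\section{Minimal surfaces with linear area growth}\label{sec:area}

Throughout this section $N=2^k\geq4$, $\ell\geq N/2$, and
\[
 m\triangleq\ell(N-1),\qquad\xi\triangleq e^{2\pi i/m}.
\]

\subsection{The surface and its symmetries}

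Let $F$ be the field with $N$ elements, and let $\gamma$ generate its multiplicative group $F^*$. The characters of the additive group of $F$ are
\[
 \chi_\alpha(h)\triangleq(-1)^{\Tr(\alpha h)},\qquad\alpha\in F,
\]
where $\Tr:F\to\mathbb F_2$ is the trace.

For $j\in\mathbb Z/m$, let $I_j\subset\partial D$ be the closed arc from $\xi^j$ to $\xi^{j+1}$. For $z\in\overline D$, let $F_z$ be the additive subgroup generated by those $\gamma^j$ with $z\in I_j$. It has order $1$ in $D$, order $2$ inside an arc, and order $4$ at a vertex $\xi^j$. Define
\[
 M\triangleq(F\times\overline D)/\!\sim,\qquad
 (h,z)\sim(h',z)\iff h-h'\in F_z.
\]
Thus $M$ consists of $N$ polygons with $m$ sides, four of which meet at each vertex. It is a closed surface with $\chi(M)=N(1-m/4)$.

The powers of $\gamma$ exhaust $F^*$, so $M$ is connected. If $M$ were orientable, some additive character would equal $-1$ on all of $F^*$. This is impossible, since a sum of two distinct nonzero elements is nonzero.

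The conformal structure of $D$ extends to $M$, by reflection across the sides and by a square root at each vertex. We identify $D$ with $\{0\}\times D$. The maps
\[
 \tau_a(h,z)\triangleq(h+a,z)\quad(a\in F),\qquad\sigma(h,z)\triangleq(\gamma h,\xi z)
\]
generate a finite group of conformal transformations of $M$. Fix a smooth invariant metric in the conformal class.

Set $L\triangleq9N$. We consider $H^1$ maps
\[
 f=\bigl(\zeta,(x_\alpha)_{\alpha\in F^*}\bigr):M\longrightarrow\C^L\oplus\R^{F^*},\qquad|f|=1,
\]
which satisfy
\begin{equation}\label{eq:equiv}
 \zeta\circ\tau_a=\zeta,\qquad x_\alpha\circ\tau_a=\chi_\alpha(a)x_\alpha,\qquad
 \zeta\circ\sigma=\xi\zeta,\qquad x_\alpha\circ\sigma=x_{\alpha\gamma}.
\end{equation}
We call such maps \emph{admissible}. The conditions \eqref{eq:equiv} express equivariance for an orthogonal representation with no nonzero fixed vector. We shall see that only one of the $L$ complex coordinates is needed in the end.

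For $\alpha\in F^*$, let $J_\alpha$ be the union of the arcs $I_j$ with $\chi_\alpha(\gamma^j)=-1$. It is nonempty. Restriction to $D$ identifies the $H^1$ functions on $M$ of character $\chi_\alpha$ with
\[
 H_\alpha\triangleq\{\phi\in H^1(D):\phi=0\text{ on }J_\alpha\},
\]
and the $F$-invariant ones with $H^1(D)$. So an admissible map is the same as an $H^1$ map from $D$ to the unit sphere such that
\begin{equation}\label{eq:disk}
 \zeta(\xi z)=\xi\zeta(z),\qquad x_\alpha(\xi z)=x_{\alpha\gamma}(z),\qquad x_\alpha\in H_\alpha.
\end{equation}

\subsection{The equivariant minimizer}

\begin{lemma}\label{lem:min}
There is an admissible map $f$ of least Dirichlet energy with the following properties.
\begin{enumerate}
\item[{\rm(1)}] It is a branched minimal immersion, and $\Area(f)<2\pi N$.
\item[{\rm(2)}] For $z\in\overline D$, we have $x_\alpha(z)>0$ if $\chi_\alpha$ is trivial on $F_z$, and $x_\alpha(z)=0$ otherwise.
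\item[{\rm(3)}] The map $\zeta$ is not identically zero.
\item[{\rm(4)}] Every smooth $F$-invariant function $\eta:M\to\C$ with $\eta\circ\sigma=\xi\eta$ satisfies
\begin{equation}\label{eq:stable}
 \int_M|\nabla\eta|^2\,dA\geq2\int_M|\eta|^2\,dA.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The formulas
\begin{equation}\label{eq:test}
 \zeta=\frac{2z}{1+|z|^2}\,e_1,\qquad x_\alpha=\frac1{\sqrt{N-1}}\,\frac{1-|z|^2}{1+|z|^2}
\end{equation}
satisfy \eqref{eq:disk} and map $D$ conformally onto a hemisphere. They define an admissible map of energy $\frac12\int_M|\nabla f|^2=2\pi N$. The admissible class is weakly closed in $H^1$, so a minimizer $f$ exists. Replacing $x_\alpha$ by $|x_\alpha|$ on $D$, we may assume that $x_\alpha\geq0$ there.

Averaging test fields over the symmetry group shows that $f$ is weakly harmonic on $M$. By H\'elein's theorem \cite{Helein}, a weakly harmonic map from a surface to a round sphere is smooth. The map \eqref{eq:test} is not smooth on $M$. Indeed, since $k\geq2$, some $x_\alpha$ is even across $I_0$, and its normal derivative there is not zero. Hence the energy of $f$ is less than $2\pi N$. Also $f$ is not constant, since there is no fixed unit vector.

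It remains to prove conformality. The function $\Phi\triangleq z^2\langle f_z,f_z\rangle$ is holomorphic in $D$, vanishes at $0$, and satisfies $\Phi(\xi z)=\Phi(z)$. The reflection $\tau_{\gamma^j}$ fixes $I_j$ and acts isometrically on the target. So the normal and tangential derivatives of $f$ are orthogonal along $I_j$, and $\Phi$ is real there. Since $f$ is smooth in the square-root coordinate at a vertex, $\Phi=O(|z-\xi^j|^{-1})$.

By Schwarz reflection, $\Phi(z)=R(z^m)$ for a rational function $R$ whose only possible pole is a simple pole at $1$. As $R$ vanishes at both $0$ and $\infty$, it is zero. Thus $f$ is weakly conformal, and its area equals its energy.

(2) By \eqref{eq:disk}, $\zeta(0)=0$ and all $x_\alpha(0)$ are equal, hence positive. Each $x_\alpha$ is nonnegative and superharmonic in $D$, so it is positive in $D$. If $z\in\partial D$ and $\chi_\alpha$ is trivial on $F_z$, then $x_\alpha\geq0$ in a neighborhood of $z$ in $M$, and the strong maximum principle gives $x_\alpha(z)>0$. In the other case \eqref{eq:equiv} gives $x_\alpha(z)=0$.

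(3) Suppose that $\zeta\equiv0$. Since $\gamma^{N-1}=1$, the map $f|_D$ is then invariant under the rotation by $\xi^{N-1}$, which has order $\ell$. By \eqref{eq:branch}, $\ell$ divides $\nu(0)$. Lemma~\ref{lem:branched}(1) gives $\Area(f)\geq4\pi\ell\geq2\pi N$, contrary to (1).

(4) By (1) and Lemma~\ref{lem:branched}(2), the coordinates of $f$ span a real space of dimension less than $17N/2<L$. So the $L$ components of $\zeta$ are linearly dependent over $\C$. After a unitary change of coordinates in $\C^L$, the last one vanishes. The maps
\[
 f_\varepsilon\triangleq\frac{f+\varepsilon\eta e_L}{\sqrt{1+\varepsilon^2|\eta|^2}}
\]
are admissible, and their energy is
\[
 \Area(f)+\frac{\varepsilon^2}2\int_M\bigl(|\nabla\eta|^2-2|\eta|^2\bigr)\,dA+O(\varepsilon^4).
\]
The minimality of $f$ gives \eqref{eq:stable}.
\end{proof}

\subsection{The first eigenspace}

Fix $f$ as in Lemma~\ref{lem:min}. We study the spectrum one character of $F$ at a time.

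\begin{lemma}\label{lem:ground}
Let $\alpha\in F^*$.
\begin{enumerate}
\item[{\rm(1)}] Every $\phi\in H_\alpha$ satisfies $\int_D|\nabla\phi|^2dA\geq2\int_D\phi^2dA$, with equality only for multiples of $x_\alpha$.
\item[{\rm(2)}] Let $\phi$ be the restriction to $\overline D$ of an $F$-invariant eigenfunction with eigenvalue $\lambda\leq2$. If $\lambda=2$, we also allow a multiple of $x_\alpha$ to be added. If $\phi$ changes sign in $D$, then the closure of each nodal domain $U\subset D$ contains a point of $J_\alpha$ at which $\phi\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\phi$ minimizes the Rayleigh quotient in $H_\alpha$, so does $|\phi|$. Hence $\phi$ has no zero in $D$, and the lowest eigenvalue is simple. Since $\phi$ is not orthogonal to the positive eigenfunction $x_\alpha$, this eigenvalue is $2$.

(2) We have $\int_D\langle\nabla\phi,\nabla\eta\rangle\,dA=\lambda\int_D\phi\eta\,dA$ for every $\eta\in H_\alpha$. If the conclusion fails for $U$, then $\eta\triangleq\phi\mathbf 1_U$ belongs to $H_\alpha$ and has Rayleigh quotient $\lambda\leq2$. By (1), it is a nonzero multiple of $x_\alpha$. This is impossible, since $\eta$ vanishes somewhere in $D$.
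\end{proof}

Let $\lambda$ be the least positive eigenvalue with an $F$-invariant eigenfunction, and let $\cU$ be the space of real $F$-invariant eigenfunctions with eigenvalue $\lambda$. On $D$, this is the first nonzero Neumann eigenspace. Lemma~\ref{lem:min}(3) gives $\lambda\leq2$.

\begin{lemma}\label{lem:neumann}
Every nonzero $\phi\in\cU$ has exactly two nodal domains in $D$ and does not alternate on $\partial D$. Moreover $\lambda=2$. After a unitary change of coordinates, $\zeta$ takes values in $\C$ and
\[
 \cU=\{\re(c\zeta):c\in\C\},\qquad\dim\cU=2.
\]
\end{lemma}

\begin{proof}
Courant's theorem shows that $\phi$ has exactly two nodal domains. If $\phi$ alternated on $\partial D$, we could join the two positive points within one domain and the two negative points within the other. The two paths would cross, which is absurd.

By Lemma~\ref{lem:ground}(2), $\phi$ takes both signs on $\partial D$. Since it does not alternate, there is an arc on which $\phi\geq0$ and outside which $\phi\leq0$. Some function $a+b\cos\theta+c\sin\theta$ is positive in the interior of this arc and negative outside its closure. Its product with $\phi$ has positive integral. Consequently,
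\begin{equation}\label{eq:modes}
 \text{the Fourier coefficients of $\phi|_{\partial D}$ of orders $0,1,-1$ do not all vanish.}
\end{equation}

Decompose $\cU\otimes\C=\bigoplus_{j\in\mathbb Z/m}\cU_j$, where $\eta(\xi z)=\xi^j\eta(z)$ for $\eta\in\cU_j$. The boundary values of such an $\eta$ contain only frequencies congruent to $j$ modulo $m$. Note that $m\geq6$.

A real element of $\cU_0$ that takes both signs on $\partial D$ alternates there, so $\cU_0=0$. Applying \eqref{eq:modes} to real and imaginary parts gives $\cU_j=0$ for $j\neq0,\pm1$. It also shows that the Fourier coefficient of order $1$ is injective on $\cU_1$. Since $\cU_{-1}=\overline{\cU_1}$ and $\cU\neq0$, the space $\cU_1$ has complex dimension one.

Applying \eqref{eq:stable} to a generator of $\cU_1$ gives $\lambda\geq2$, so $\lambda=2$. All components of $\zeta$ therefore lie in $\cU_1$, and they are multiples of a single function. This proves the remaining statements.
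\end{proof}

From now on we regard $f$ as a map into the unit sphere $\sph^N$ of $\C\oplus\R^{F^*}$.

\subsection{Embeddedness}

The next argument follows Rad\'o's method for proving the injectivity of harmonic maps.

\begin{lemma}\label{lem:injective}
Fix $\alpha\in F^*$. The map $w\triangleq\zeta/x_\alpha:D\to\C$ is an injective local diffeomorphism, and $\zeta$ is injective on $\partial D$.
\end{lemma}

\begin{proof}
Suppose that $dw$ is singular at $z_0\in D$. Then $d\re(cw)=0$ at $z_0$ for some $c\neq0$. With $b\triangleq\re(cw(z_0))$, the function
\[
 \phi\triangleq\re(c\zeta)-bx_\alpha
\]
has a singular zero at $z_0$. It is not identically zero: otherwise evaluation at $0$ would give $b=0$, and then $\re(c\zeta)\equiv0$. By Lemmas~\ref{lem:ground}(2) and~\ref{lem:cross}, $\phi$ alternates on $J_\alpha$. But $\phi=\re(c\zeta)$ on $J_\alpha$, and this contradicts Lemma~\ref{lem:neumann}. Hence $w$ is a local diffeomorphism.

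It follows that, for each $c\neq0$, the set
\[
 \Gamma_c\triangleq\{z\in D:\re(c\zeta(z))=0\}
\]
is a properly embedded curve along which $\im(cw)$ has nonzero derivative. Each component separates $D$, and $\re(c\zeta)$ has only two nodal domains. So $\Gamma_c$ is a single open arc, it passes through $0$, and $\im(cw)$ is strictly monotone along it. Two points with the same value of $w$ lie on a common $\Gamma_c$, so they coincide.

The nodal set of $\re(c\zeta)$ in $M$ is a finite graph. Thus $\Gamma_c$ has at most two limit points on $\partial D$, namely its ends. Every zero $z\in\partial D$ of $\re(c\zeta)$ is one of these. Indeed, the function takes both signs near $z$ in $M$, and by $F$-invariance it takes both signs near $z$ in $D$. In particular $\zeta$ has no zero on $\partial D$, because \eqref{eq:disk} would then produce $m>2$ zeros.

Finally, suppose that $\zeta(z)=\zeta(z')$ for distinct $z,z'\in\partial D$, and choose $c$ with $c\zeta(z)=i$. Then $z$ and $z'$ are the two ends of $\Gamma_c$, and $\im(cw)>0$ near both ends. This is impossible, since $\im(cw)$ is strictly monotone on $\Gamma_c$ and vanishes at $0$.
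\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:area}]
We first show that $f$ has no branch points. In $D$ this follows from Lemma~\ref{lem:injective}. Let $z\in\partial D$. The one or two elements $\gamma^j$ with $z\in I_j$ are linearly independent over $\mathbb F_2$, so we can choose $\alpha$ such that $\chi_\alpha=-1$ on exactly one of them. Near $z$ in $M$, the function $x_\alpha$ vanishes on the smooth fixed curve of the corresponding reflection. By Lemma~\ref{lem:min}(2), it is positive on one side of this curve. Hopf's boundary lemma gives $dx_\alpha(z)\neq0$. Since $f$ is weakly conformal and equivariant, it is an immersion.

Next suppose that $f(h,z)=f(h',z')$. Then $\zeta(z)=\zeta(z')$. Taking absolute values, we also get $x_\alpha(z)=x_\alpha(z')$ for all $\alpha$. The points of $D$ are exactly those at which all $x_\alpha$ are positive, so $z$ and $z'$ lie both in $D$ or both on $\partial D$. In either case Lemma~\ref{lem:injective} gives $z=z'$. By Lemma~\ref{lem:min}(2), $\chi_\alpha(h-h')=1$ for every character that is trivial on $F_z$. Hence $h-h'\in F_z$, and $f$ is an embedding.

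The $N+1$ functions $\re\zeta$, $\im\zeta$ and $x_\alpha$ are linearly independent. This follows from Lemma~\ref{lem:neumann} and the fact that the $x_\alpha$ belong to distinct nontrivial characters. So $f$ is linearly full.

Statement (1) is Lemma~\ref{lem:min}(1). For (2), decompose $L^2(M)$ by the characters of $F$. By Lemma~\ref{lem:ground}(1), each of the $N-1$ nontrivial characters has lowest eigenvalue $2$, with multiplicity one. By Lemma~\ref{lem:neumann}, the least positive eigenvalue for the trivial character is $2$, with multiplicity two.
\end{proof}

\subsection{Higher-dimensional minimal submanifolds}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
(1) The lower bound is \eqref{eq:WX}. For the upper bound, apply Theorem~\ref{thm:area} with the power of two in $[N,2N)$.

(2) Let $f$ be as in Theorem~\ref{thm:area}, and consider the embedding
\[
 M\times\sph^{n-2}\longrightarrow\sph^{N+n-1},\qquad
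 (p,y)\longmapsto\Bigl(\sqrt{\tfrac2n}\,f(p),\sqrt{\tfrac{n-2}n}\,y\Bigr).
\]
It is linearly full. Its coordinates are eigenfunctions with eigenvalue $n$, so it is minimal. Since $\omega_{n-2}=(n-1)\omega_n/(2\pi)$, its volume divided by $\omega_n$ equals
\[
 \frac{\Area(f)}{\pi}\,\frac{n-1}n\Bigl(1-\frac2n\Bigr)^{(n-2)/2}.
\]
The product of the last two factors is $2/(3\sqrt3)<1/2$ for $n=3$. For $n\geq4$, the last factor is at most $1/2$. In both cases the ratio is less than $N$.
\end{proof}

\begin{remark}
By the inequality $W\geq\frac12\lambda_1\Area$ of Li--Yau \cite{LiYau}, each surface in Theorem~\ref{thm:area} minimizes the Willmore energy in its conformal class, among immersions into spheres of all dimensions. Also, $2f(M)\subset\R^{N+1}$ is a closed embedded self-shrinker whose entropy is its Gaussian area $\Area(f)/(\pi e)<2N/e$. So the codimension bound of \cite{CM} has the correct order for connected embedded surfaces.
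\end{remark}

\section{Curvature gaps for minimal surfaces}\label{sec:simon}

\subsection{Eigenvalue comparison on the two-sphere}

Let $g$ be a smooth metric on the $2$-sphere, and let $T$ be its holomorphic tangent bundle. In a conformal coordinate, write $g=e^{2\varphi}|dz|^2$, so that $K=-4e^{-2\varphi}\varphi_{z\bar z}$. For $r\geq0$, we represent a section $v\,\partial_z^{\otimes r}$ of $T^r$ by its coefficient $v$, and give it the pointwise norm $e^{r\varphi}|v|$.

The operator $\bar\partial$, followed by the metric identification of $(0,1)$-forms with $T$, defines an elliptic operator $D_r:\Gamma(T^r)\to\Gamma(T^{r+1})$. This operator and its $L^2$-adjoint are
\[
 D_rv=2e^{-2\varphi}v_{\bar z},\qquad
 D_r^*w=-2e^{-(2r+2)\varphi}\bigl(e^{(2r+2)\varphi}w\bigr)_z .
\]
Set $B_r\triangleq D_r^*D_r$. Direct computation gives
\begin{align*}
 B_rv&=-4e^{-2\varphi}\bigl(v_{z\bar z}+2r\varphi_zv_{\bar z}\bigr),\\
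 D_{r-1}D_{r-1}^*v&=-4e^{-2\varphi}\bigl(v_z+2r\varphi_zv\bigr)_{\bar z}.
\end{align*}
Hence
\begin{equation}\label{eq:commutator}
 B_0=-\Delta,\qquad D_{r-1}D_{r-1}^*=B_r+2rK\quad(r\geq1).
\end{equation}

For an operator $B$ of this type, let $\mu_0(B)\leq\mu_1(B)\leq\cdots$ be its eigenvalues, counted with complex multiplicity.

\begin{lemma}\label{lem:strict}
Let $V_1\leq V_2$ be smooth real functions which are not identical. Then $\mu_i(B_r+V_1)<\mu_i(B_r+V_2)$ for every $i$.
\end{lemma}

\begin{proof}
Set $\mu\triangleq\mu_i(B_r+V_2)$, and let $S$ be the span of the first $i+1$ eigensections of $B_r+V_2$. If $\mu_i(B_r+V_1)\geq\mu$, the min-max principle gives a unit vector $v\in S$ with
\[
 \mu\leq\langle(B_r+V_1)v,v\rangle\leq\langle(B_r+V_2)v,v\rangle\leq\mu.
\]
Then $v$ is an eigensection of $B_r+V_2$, and it vanishes on the nonempty open set $\{V_1<V_2\}$. This contradicts unique continuation.
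\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
The kernel of $D_r$ is the space of holomorphic sections of $T^r=\mathcal O(2r)$, which has dimension $2r+1$. If $D_r^*w=0$, then $e^{(2r+2)\varphi}\,\overline w\,dz^{r+1}$ is a holomorphic differential of positive order on the sphere, so $w=0$.

The operators $D_{r-1}^*D_{r-1}$ and $D_{r-1}D_{r-1}^*$ have the same nonzero eigenvalues, with multiplicity. The first has a kernel of dimension $2r-1$, and the second has none. Therefore \eqref{eq:commutator} gives
\[
 \mu_{i+2r-1}(B_{r-1})=\mu_i(B_r+2rK),\qquad i\geq0,\quad r\geq1.
\]
By the min-max principle,
\begin{equation}\label{eq:step}
 2r\min K\leq\mu_{i+2r-1}(B_{r-1})-\mu_i(B_r)\leq2r\max K.
\end{equation}
If $K$ is not constant, both inequalities are strict by Lemma~\ref{lem:strict}.

Let $s^2\leq j\leq s^2+2s$. Apply \eqref{eq:step} with $i=j-r^2$, for which $i+2r-1=j-(r-1)^2$, and sum over $r=1,\dots,s$. The sum telescopes to
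\[
 s(s+1)\min K\leq\lambda_j-\mu_{j-s^2}(B_s)\leq s(s+1)\max K.
\]
Since $j-s^2\leq2s$ and $\dim\ker B_s=2s+1$, we have $\mu_{j-s^2}(B_s)=0$. This proves \eqref{eq:spectral} and its strictness.
\end{proof}

\subsection{Application to minimal surfaces}

\begin{proof}[Proof of Theorem~\ref{thm:simon}]
(1) After passing to the oriented double cover, we may assume that $M$ is a sphere. Since $\Delta f=-2f$, we have $\lambda_j=2$ for some $j\geq1$. Set $s\triangleq\lfloor\sqrt j\rfloor$. Theorem~\ref{thm:spectral} gives
\[
 \min K\leq\frac2{s(s+1)}\leq\max K,
\]
with strict inequalities unless $K$ is constant.

(2) The curvature is positive, so $M$ is a sphere or a projective plane by the Gauss--Bonnet theorem. None of the numbers $K_1,K_2,\dots$ lies in the open interval $(K_{s+1},K_s)$. By (1), $K$ is therefore constant and equal to $K_s$ or $K_{s+1}$.
\end{proof}

By Calabi's classification \cite{Calabi}, the surface in (2) is, after lifting to the $2$-sphere, the standard immersion by spherical harmonics of degree $s$ or $s+1$.

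\end{document}
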